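# Sharp regularity thresholds for the $\sigma_k$-Yamabe equation and for augmented Hessian equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duncan and Nguyen proved that $W^{2,p}$ solutions of the $\sigma_k$-Yamabe equation on Euclidean domains are $C^{1,1}$ if $p>kn/2$ in the positive case, or $p>(k+1)n/2$ in the negative case. They asked for the sharp exponents. For Lipschitz solutions and Hölder continuous right-hand sides, we show that the sharp conditions are $p\ge k$ and $p\ge (n+k(k-1))/2$, respectively. The second condition suffices for every augmented $k$-Hessian equation, with no structural assumption. We also show that the sharp Hölder condition is $u\in C^{1,\beta}$ with $\beta>(k-1)/(k+1)$.

## 1. Introduction

Let $2\le k\le n$. Let $\Gamma$ be the cone of symmetric $n\times n$ matrices with $\sigma_1,\dots,\sigma_k>0$, and put $F=\sigma_k^{1/k}$. For a function $g(x,z,\xi)$ write $g[u]=g(x,u,Du)$. On a domain $\Omega\subset\mathbb R^n$ we study

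$$F(A[u])=f[u],\qquad A[u]:=D^2u-H[u]\in\Gamma. \tag{1}$$

Throughout, $H\in C^{1,1}_{\rm loc}$ is symmetric-matrix valued and $0<f\in C^{0,\alpha}_{\rm loc}$ for some $\alpha\in(0,1]$. Both are defined for $x\in\Omega$, $\xi\in\mathbb R^n$, and $z$ in an open interval containing the range of $u$.

For $w>0$ put $A_w=D^2w-\frac{|Dw|^2}{2w}I$. The $\sigma_k$-Yamabe equations are

$$F(\pm A_w)=f[w],\qquad \pm A_w\in\Gamma. \tag{Y$^\pm$}$$

They have the form (1) with $u=\pm w$ and $H=\frac{|\xi|^2}{2z}I$. The constant curvature equation is the case $f=1/w$.

A *strong solution* is a $W^{2,1}_{\rm loc}$ function satisfying (1) almost everywhere. A continuous $u$ is a *supersolution* if $F(A[\varphi])\le f[\varphi]$ at every point where a $C^2$ function $\varphi$ touches $u$ from below and $A[\varphi]\in\Gamma$. It is a *viscosity solution* if, in addition, $A[\varphi]\in\Gamma$ and $F(A[\varphi])\ge f[\varphi]$ wherever $\varphi$ touches $u$ from above. We call $u$ *classical* if near each point it is $C^{2,\alpha'}$ for some $\alpha'>0$.

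### Previous results

- Duncan and Nguyen [DN] proved, for $f\in C^{1,1}$, that $W^{2,p}$ strong solutions are $C^{1,1}$ if $p>kn/2$ for (Y$^+$), and if $p>(k+1)n/2$ for (Y$^-$) or any scalar $H$. For general $H$ they need $p>3n/2$ when $k=2$, and $p>kn$ when $k\ge3$.
- Duncan [D] obtained a priori estimates for $C^4$ solutions, with $H,f\in C^2$, in terms of the $C^1$ and $W^{2,p}$ norms. He needs $p>n+k(k-1)$ in general, and $p>k(k-1)$ if $H$ and $f$ are convex in $\xi$. His results also cover Riemannian manifolds and other operators, which we do not treat.
- For $H=0$ and $f=f(x)$, Lyu [L] recently improved Urbas' condition $p>k(n-1)/2$ [U] to the sharp conditions $u\in W^{2,k(k-1)/2}$ or $u\in C^{1,\beta}$ with $\beta>1-2/k$. See also [IR], and [CM] for $k=n$. Theorem 3 shows that these thresholds fail for (Y$^-$).
- For smooth solutions and data, interior estimates are known for (Y$^+$) [GW, Ch], and under condition (2) below [MTW, JT]. Hölder data are treated in [LTW] for optimal transport potentials satisfying (2). In the negative cone, purely interior estimates fail [STW].

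### New results

Set
$$p_*=\frac{n+k(k-1)}2,\qquad \beta_*=\frac{k-1}{k+1}.$$

**Theorem 1.** *Let $u$ be locally Lipschitz. Suppose that either*

1. *$u$ is a strong or viscosity solution of (1) in $W^{2,p_*}_{\rm loc}$, or*
2. *$u$ is a viscosity solution of (1) in $C^{1,\beta}_{\rm loc}$ with $\beta>\beta_*$.*

*Then $u$ is classical. In particular this applies to (Y$^-$).*

**Theorem 2.** *(a) Every locally Lipschitz strong solution of (Y$^+$) in $W^{2,k}_{\rm loc}$ is classical.*

*(b) Suppose that $H\in C^2$ satisfies the strict Ma–Trudinger–Wang condition*
$$\sum \partial^2_{\xi_a\xi_b}H_{ij}\,e_ie_j\eta_a\eta_b>0\quad\text{for all unit vectors } e\perp\eta, \tag{2}$$
*as it does for (Y$^+$). Then every locally Lipschitz viscosity solution of (1) is classical.*

The proofs give estimates. For $B_{2R}\Subset\Omega$, they bound $\|D^2u\|_{L^\infty(B_R)}$ in terms of $n,k,R,H,f$ and the range and Lipschitz constant of $u$ on $\overline B_{2R}$. Theorem 2 needs nothing more. In case 2 of Theorem 1 the bound also depends on $\beta$ and $\|u\|_{C^{1,\beta}}$. In case 1 it also depends on the rate at which $\int_{B_r(x)}|D^2u|^{p_*}\to0$ as $r\to0$, uniformly in $x$. This rate is controlled by $\|u\|_{W^{2,p}}$ for any $p>p_*$.

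The Lipschitz hypothesis is automatic when $p>n$. Since $\max\{n,p_*\}\le kn/2$, Theorem 1 contains all the regularity theorems of [DN]. It also halves the general exponent of [D], and it requires no derivatives of $f$.

**Theorem 3 (sharpness).** *Near $0\in\mathbb R^n$, each of the following equations has a Lipschitz strong solution in the stated class that is not $C^{1,1}$.*

- *(a) (Y$^+$) with $f=1/w$: in $W^{2,p}$ for all $p<k$.*
- *(b) (Y$^-$) with $f=1/w$: in $C^{1,\beta_*}$, and in $W^{2,p}$ for all $p<(k^2-1)/2$.*
- *(c) (Y$^-$) with $f=1/w$: in $W^{2,p}$ for all $p<\frac n2+k-1$. This number is $p_*$ when $k=2$.*
- *(d) For $k\ge3$ and any given $p<p_*$, (Y$^-$) with some Hölder continuous $f(x)>0$: in $W^{2,p}$.*
- *(e) For $k\geq3$, equation (1) with $f\equiv1$ and some scalar $H\in C^{1,1}$: in $W^{2,p}$ for all $p<p_*$.*

*The solutions in (b)–(e) are also $C^1$ viscosity solutions.*

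Thus $k$, $p_*$ and $\beta_*$ are optimal under our hypotheses, for all $k$ and $n$. One narrower question is left open. For (Y$^-$) with $k\ge3$ and $f\in C^{1,1}$, we only locate the Sobolev threshold between $\max\{\frac n2+k-1,\frac{k^2-1}2\}$ and $p_*$.

### Method

We maximise a weighted gap between $u$ and its mollification, in both position and scale. The second order condition in the scale forces a strict gain in Jensen's inequality. This gain rules out a Hessian of size $M$ at scale $s$ unless $M^{k+1}s^2\gtrsim1$. A barrier then shows that the large Hessian occupies a volume at least of order $s^{k-1}M^{-(n-k+1)/2}$. These two bounds give $p_*$.

Maximising against a modulus of continuity goes back to Ishii and Lions [IL]; see [HLT] for a three-point version for Hessian equations. For $H=0$, Lyu [L] uses mollified subsolutions, maximisation over the radius, and convex Monge–Ampère barriers. Example (b) is of Heinz–Lewy type, as in [STW].

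## 2. Preliminaries

We use the following standard facts [G, CNS].

**(G1)** $\Gamma$ is an open convex cone and a component of $\{\sigma_k>0\}$. Its closure contains the nonnegative matrices, and $F$ is concave on $\overline\Gamma$. Hence $X+Y\in\Gamma$ and $F(X+Y)\ge F(X)+F(Y)$ for $X\in\Gamma$, $Y\in\overline\Gamma$. Each $X\in\Gamma$ has at least $k$ positive eigenvalues and satisfies $|X|\le\operatorname{tr}X$.

**(G2)** For $X,Y\in\Gamma$, the matrix $T(X)=\partial\sigma_k/\partial X$ is positive definite, $T(X):X=k\sigma_k(X)$, and $T(X):Y\ge kF(X)^{k-1}F(Y)$.

**(G3)** For $Y\in\Gamma$ and $X\in\overline\Gamma$ there are $0\le\lambda_1\le\dots\le\lambda_k$ with
$$\sigma_k(Y+tX)=\sigma_k(Y)\prod_i(1+t\lambda_i).$$
Moreover $X-\lambda_1Y$ and $\lambda_kY-X$ lie in $\overline\Gamma$.

**Lemma 4 (strict Jensen inequality).** *Let $X$ be a random matrix with values in a compact subset of $\Gamma$, and let $Y=\mathbb EX$. Then*
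$$\log F(Y)\ge\mathbb E\log F(X)+\frac1{4k}\Big(\mathbb E\Big|\frac{\operatorname{tr}X}{\operatorname{tr}Y}-1\Big|\Big)^2.$$

*Proof.* Let $\Phi(t)=t-1-\log t$. This function is convex and $\Phi(t)\ge(\sqrt t-1)^2$. In (G3), $\sum\lambda_i$ is linear in $X$, so its mean is $k$. Also $\prod\lambda_i=\sigma_k(X)/\sigma_k(Y)$. Therefore
$$\mathbb E\sum_i\Phi(\lambda_i)=k\big(\log F(Y)-\mathbb E\log F(X)\big).$$
Put $\tau=\operatorname{tr}X/\operatorname{tr}Y$. Taking traces in the last assertion of (G3) gives $\lambda_1\le\tau\le\lambda_k$, so $\Phi(\tau)\le\sum\Phi(\lambda_i)$. Finally, since $\mathbb E\tau=1$,
$$(\mathbb E|\tau-1|)^2\le\mathbb E(\sqrt\tau+1)^2\;\mathbb E(\sqrt\tau-1)^2\le4\,\mathbb E\Phi(\tau).\qquad\square$$

**Normalisation.** In Sections 2–5, $u$ is a locally Lipschitz strong or viscosity solution. After translating and rescaling we assume $\overline B_3\subset\Omega$. Estimates proved on $B_{3/4}$ extend to all compact subsets of $\Omega$ by covering.

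Put $J(y)=(y,u(y),Du(y))$. Fix a compact convex set $\Sigma$ containing $J(y)$ for a.e. $y\in B_3$, and containing the 1-jet of any $C^1$ function at a point of $B_3$ where it touches $u$. For example, take $\Sigma=\overline B_3\times[\min u,\max u]\times\overline B_L$, where $L$ is the Lipschitz constant. Positive constants $c,C$ may depend on $n,k,\alpha$, a bound for $\Sigma$, $\|H\|_{C^{1,1}(\Sigma)}$ and $\|\log f\|_{C^{0,\alpha}(\Sigma)}$.

Let $\rho$ be the standard mollifier. It is radially nonincreasing, is positive exactly on $B_1$, and satisfies $|D\rho|^2\le C\rho$. Write $g_s(x)=\int g(x+sz)\rho(z)\,dz$ and
$$\mathcal A_s=D^2u_s-(H[u])_s.$$
Then, wherever $B_s(x)\Subset B_3$,
$$\mathcal A_s\in\Gamma,\qquad \log F(\mathcal A_s)\ge(\log f[u])_s. \tag{3}$$

For strong solutions, (3) is Jensen's inequality. For viscosity solutions, use the sup-convolution $u^\epsilon(x)=\max_y\{u(y)-|x-y|^2/2\epsilon\}$, and put $J^\epsilon(x)=(y,u(y),(y-x)/\epsilon)$ at a maximiser $y$. At almost every $x$, the matrix $D^2u^\epsilon-H(J^\epsilon)$ lies in $\Gamma$ and has $F\ge f(J^\epsilon)$. The singular part of $D^2u^\epsilon$ is nonnegative, by semiconvexity. Jensen's inequality therefore gives (3) with $u^\epsilon$, $H(J^\epsilon)$, $f(J^\epsilon)$ in place of $u$, $H[u]$, $f[u]$. Since $J^\epsilon\to J$ boundedly at points of differentiability of $u$, we may let $\epsilon\to0$.

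## 3. Strong solutions as supersolutions

We allow $p<n$, so Bony's maximum principle is not available. We use the divergence structure instead.

**Lemma 5.** *Let $u\in W^{2,k}$ be a Lipschitz strong solution.*

*(a) There is a constant $C_1$ such that $D^2\varphi(x_0)-C_1I\notin\Gamma$ whenever $\varphi\in C^2$ touches $u$ from below at $x_0\in B_3$.*

*(b) If $u\in C^1$, or if the equation is (Y$^+$), then $u$ is a supersolution.*

*Proof.* We may assume that the touching is strict. Suppose that $|H[u]-H_0|\le\epsilon$ and $f[u]\le f_0$ a.e. near $x_0$, for constants $H_0,\epsilon,f_0$. Put $Y=D^2\varphi-H_0-2k\epsilon I$. We claim that
$$Y(x_0)\in\Gamma\ \Longrightarrow\ F(Y(x_0))\le f_0. \tag{4}$$

Let $X=D^2u-H_0+\epsilon I$ and $T=T(X)$. Then $X=A[u]+E$ with $0\le E\le2\epsilon I$, so $X\in\Gamma$. By (G3), $t\mapsto\sigma_k(A[u]+tE)$ is convex for $t\geq0$. Hence
$$\sigma_k(X)\le\sigma_k(A[u])+T:E\le f_0F(X)^{k-1}+2\epsilon\operatorname{tr}T.$$
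If (4) fails, this and (G2) give, a.e. near $x_0$,
$$T:D^2(\varphi-u)=T:Y+(2k+1)\epsilon\operatorname{tr}T-k\sigma_k(X)>0.$$
But $X$ is the Hessian of a $W^{2,k}$ function, so $T\in L^{k/(k-1)}$ is divergence free, by [R] and approximation. For small $\tau>0$, the function $\eta=(\varphi-u+\tau)_+$ is supported near $x_0$, and
$$\int\eta\,T:D^2(\varphi-u)=-\int TD\eta\cdot D\eta\le0.$$
This contradiction proves (4).

Taking $H_0=0$, $\epsilon=\sup_\Sigma|H|$ and $f_0=\sup_\Sigma f$ gives (a). If $u\in C^1$, take $H_0=H[u](x_0)$ and $f_0=f[u](x_0)+\epsilon$, and let $\epsilon\to0$. This gives the first case of (b).

Now let $u=w$ solve (Y$^+$). Suppose that $A_\varphi\in\Gamma$ and $F(A_\varphi)>f[\varphi]$ at $x_0$. Put $\psi=\varphi/w\le1$ and $T=T(A_w)$. For smooth $w$, [DN, Lemma 3.1] and the identity $D(|Dw|^2/2w)=A_wDw/w$ give
$$\operatorname{div}T=w^{-1}\big((n-k+1)T-(\operatorname{tr}T)I\big)Dw.$$
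Expanding $A_\varphi=A_{w\psi}$, we obtain
$$\operatorname{div}\big(w^{k+1-n}TD\psi\big)=w^{k-n}\,T:\Big(A_\varphi-\psi A_w+\frac{w|D\psi|^2}{2\psi}I\Big).$$
By mollification this holds weakly for Lipschitz $w\in W^{2,k}$. Test it with $\eta=(\psi-1+\tau)_+\le\tau$ and drop the last term, which is nonnegative. This gives
$$0\ge\int\eta\,w^{k-n}\,T:(Y-\psi A_w),\qquad Y:=A_\varphi+\tau^{-1}w\,D\psi\otimes D\psi.$$

By (G3), $\sigma_k(Y)\ge\sigma_k(A_\varphi)+c|D\psi|^2/\tau$ near $x_0$, with $c$ independent of $\tau$. By continuity of $f$, there is $\epsilon>0$ such that $F(A_\varphi)>f[w]$ at points near $x_0$ where $|D\psi|\le\epsilon$. Where $|D\psi|>\epsilon$, we have $F(Y)>\sup_\Sigma f$ once $\tau$ is small. Thus $F(Y)>F(A_w)$ a.e. on $\{\eta>0\}$. By (G2) the integrand is positive there, a contradiction. $\square$

## 4. The touching lemma

Fix $C_0$ with $H+2C_0I\ge I$ on $\Sigma$, and let $v=u+C_0|x|^2$. By (3), $D^2v_s\in\Gamma$, and $\mu=\Delta v$ is a positive measure. For $x\in B_2$ and $0<s\le1$ define the gap
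$$G(x,s)=v_s(x)-v(x)=u_s(x)-u(x)+C_0's^2.$$
Then $0<G\le Cs$. Primes on $G$ denote derivatives in $s$.

Put $\kappa(z)=\int_{|z|}^\infty r\rho(r)\,dr$ and $\chi=|z|^2\rho-n\kappa$. Then $D\kappa=-z\rho$, $\int\chi=0$ and $|\chi|\le C\rho$. Integration by parts gives
$$\frac{G'}s=s^{-n}\!\int\kappa\Big(\frac{y-x}s\Big)d\mu(y),\qquad G''-\frac{G'}s=s^{-n}\!\int\chi\Big(\frac{y-x}s\Big)d\mu(y). \tag{5}$$
In particular $G$ increases in $s$. Integrating $G'$ over $[3s/2,2s]$ yields
$$|D^2v_s(x)|\le\Delta v_s(x)\le Cs^{-n}\mu(B_s(x))\le Cs^{-2}G(x,2s). \tag{6}$$

Suppose that $G(\cdot,2s)\le Ms^2$ on $B_{2s}(x)$, and let $l$ be the affine function tangent to $v_s$ at $x$. Then
$$\sup_{B_{2s}(x)}|v-l|\le CMs^2,\qquad s^{-n}\!\int_{B_s(x)}|Dv-Dl|^2\le CM^2s^2. \tag{7}$$
The first bound follows from (6) and $0\le v_s-v\le Ms^2$. The second is Caccioppoli's inequality for the nonnegative subharmonic function $v-l+CMs^2$.

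We call $H\in C^2$ *uniformly convex* if $D_\xi^2(He\cdot e)\ge cI$ on $\Sigma$ for all unit vectors $e$. In that case constants may also depend on this lower bound.

**Lemma 6.** *Suppose that $u$ is also a supersolution. For each $K\ge1$ there is $C_K$ with the following property. Let $x\in B_1$, $M\ge1$, $0<\delta\le1$ and $0<s\le\delta/C_K$. Suppose that $\phi\in C^2$, that $\varphi=u_s+\phi$ touches $u$ from below at $x$, and that*
$$\begin{gathered} Ms\le K,\qquad \sup_{B_{2s}(x)}G(\cdot,2s)\le KMs^2,\\ (G'/s-G'')(x,s)\ge\delta M,\qquad |\phi(x)|+|D\phi(x)|\le KM^2s^2.\end{gathered} \tag{8}$$

*(a) If $D^2\phi(x)\ge-KM^2s^2I$, then $\delta^2\le C_K(M^{k+1}s^2)^{\alpha/2}$.*

*(b) If $D^2\phi(x)-C_KM^2s^2I\in\Gamma$, then $M\le C(K,\delta)$.*

*(c) If $H$ is uniformly convex and $|\phi|+|D\phi|+|D^2\phi|\le\delta^2M^2s^2/C_K$ at $x$, then $M\le C(K,\delta)$.*

*Proof.* Constants may depend on $K$, and functions are evaluated at $x$. The mean of $J$ is $\bar J:=J_s=(x,u_s,Du_s)\in\Sigma$. By (6) and (7),
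$$|\mathcal A_s|\le CM,\qquad \int|J(x+sz)-\bar J|^2\rho(z)\,dz\le CM^2s^2. \tag{9}$$
Write
$$A[\varphi]=\mathcal A_s+D^2\phi+\big((H[u])_s-H(\bar J)\big)+\big(H(\bar J)-H[\varphi]\big). \tag{10}$$
Expand $H$ to first order about $\bar J$. The linear term has mean zero, so the first bracket is $O(M^2s^2)$ by (9). The second bracket is $O(|\phi|+|D\phi|)$.

*The gain in Jensen's inequality.* The measure $\nu=\mu-(2nC_0+\operatorname{tr}H[u])\,dy$ is nonnegative, since its mollifications are $\operatorname{tr}\mathcal A_\epsilon$. From (5), (8), (9) and $\int\chi=0$,
$$\Big|s^{-n}\!\int\chi\Big(\frac{y-x}s\Big)d\nu(y)\Big|\ge\delta M-CMs\ge\frac{\delta M}2.$$
Since $|\chi|\le C\rho$, it follows that
$$\operatorname{tr}\mathcal A_s\ge c\delta M. \tag{11}$$
Apply Lemma 4 to $X(z)=\mathcal A_\epsilon(x+sz)$ with the probability measure $\rho\,dz$. We have
$$\mathbb E|\operatorname{tr}X-\operatorname{tr}\mathbb EX|\ge c\Big|\int\chi\operatorname{tr}X\,dz\Big|,$$
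and the limit of the right side as $\epsilon\to0$ is at least $c\delta M$. Using (3) and $\operatorname{tr}\mathcal A_s\le CM$, we get
$$\log F(\mathcal A_s)\ge(\log f[u])_s+c\delta^2\ge\log f[\varphi]+c\delta^2-C(Ms)^\alpha. \tag{12}$$
The last step uses (9) and $|\phi|+|D\phi|\le K^2Ms$.

*Proof of (a).* We may assume that $\theta=M^{k+1}s^2$ is small. By (10), $A[\varphi]\ge\mathcal A_s-t_0I$ with $t_0=CM^2s^2$. Since $\sigma_k(\mathcal A_s)\ge c$ and $|\mathcal A_s|\le CM$,
$$\sigma_k(\mathcal A_s-tI)\ge\sigma_k(\mathcal A_s)-CM^{k-1}t_0\ge(1-C\theta)\sigma_k(\mathcal A_s)>0\qquad(0\le t\le t_0).$$
So this segment stays in $\Gamma$, and $A[\varphi]\in\Gamma$. The supersolution property gives $\log f[\varphi]\ge\log F(\mathcal A_s)-C\theta$. By (12), $c\delta^2\le C\theta+C(Ms)^\alpha\le C\theta^{\alpha/2}$.

*Proof of (b) and (c).* We may assume that $\delta M$ is large. We claim that in both cases
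$$A[\varphi]-\mathcal A_s-tI\in\overline\Gamma,\qquad t=c\delta^2M^2s^2. \tag{13}$$
In case (b) this follows from (10) if $C_K$ is large.

In case (c), put $V=\int|Du(x+sz)-Du_s(x)|^2\rho\,dz$. By Taylor's formula and uniform convexity, the first bracket in (10) is at least $(cV-Cs^2)I$. Moreover,
$$sD^2u_s=-\int\big(Du(x+sz)-Du_s(x)\big)\otimes D\rho\,dz.$$
Cauchy–Schwarz and (11) give $V\ge cs^2|D^2u_s|^2\ge c\delta^2M^2s^2$. This proves (13) for large $C_K$.

By (13) and the supersolution property, $f[\varphi]\ge F(\mathcal A_s+tI)\ge F(\mathcal A_s)$. Then (12) forces $(Ms)^\alpha\ge c\delta^2$, so $t\ge c(K,\delta)$. Finally,
$$C\ge\sigma_k(\mathcal A_s+tI)\ge t^{k-1}\operatorname{tr}\mathcal A_s\ge c(K,\delta)M.\qquad\square$$

## 5. Proofs of Theorems 1 and 2

### 5.1. Choosing a point and a scale

Let $\omega_0$ be one of the functions
$$s^{2-a}\quad(0<a<1),\qquad 2s^2-s^{2+\eta}\quad(0<\eta<\tfrac12).$$
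Put $\omega=\omega_0+\epsilon s^{1/2}$, $\zeta(x)=1-|x|^2$, and
$$N=\sup_{x\in B_1,\ 0<s\le1}\frac{\zeta(x)^2G(x,s)}{\omega(s)}.$$
Since $G\le Cs$, the supremum is finite and is attained at some $(x_0,s_0)$. In each application we bound $N$ independently of $\epsilon>0$. This gives $G\le C\omega_0$ on $B_{3/4}$. We may therefore assume that $N$ is large. Constants may now depend on $a$ or $\eta$, but never on $\epsilon$.

Set $h=G(x_0,s_0)$, $M=h/s_0^2$ and $\zeta_0=\zeta(x_0)$. From $\omega\ge s^2$ and $G\le Cs$,
$$M\zeta_0^2\ge N,\qquad Ms_0\le C,\qquad s_0\le C\zeta_0^2/N. \tag{14}$$
By maximality,
$$G(x,s)\le4h\,\frac{\omega(s)}{\omega(s_0)}\qquad\text{for }|x-x_0|\le\zeta_0/4,\ 0<s\le1. \tag{15}$$
Since $\omega(2s_0)\le4\omega(s_0)$, we have $G(\cdot,2s_0)\le16h$ on $B_{2s_0}(x_0)$.

The first and second order conditions in $s$ give, at $(x_0,s_0)$,
$$\frac{G'}{s_0}-G''\ge\frac h{\omega(s_0)}\Big(\frac{\omega'(s_0)}{s_0}-\omega''(s_0)\Big)\ge\delta M.$$
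Here $\delta=a/2$ for the first choice of $\omega_0$, and $\delta=\eta s_0^\eta$ for the second.

Maximality in $x$ says that $u_{s_0}+\phi_0$ touches $u$ from below at $x_0$, where $\phi_0=C_0's_0^2-h\zeta_0^2\zeta^{-2}$. At $x_0$,
$$|\phi_0|+|D\phi_0|+|D^2\phi_0|\le Ch/\zeta_0^2\le CM^2s_0^2/N. \tag{16}$$
Thus (8) holds for $(x_0,s_0,\phi_0)$ with a fixed $K$, and $s_0\le\delta/C_K$ when $N$ is large.

### 5.2. The Hölder criterion

**Proposition 7.** *Suppose that $u$ is a supersolution, and that $u_s-u\le\Lambda s^{2-a}$ locally, for some $0<a<2/(k+1)$. Then $u$ is classical.*

*Proof.* Constants may depend on $\Lambda$. Let $\gamma=2-(k+1)a>0$, and take $\omega_0=2s^2-s^{2+\eta}$ with $\eta=\alpha\gamma/8$. The hypothesis gives $M^{k+1}s_0^2\le Cs_0^\gamma$. Lemma 6(a) then gives $s_0^{2\eta}\le Cs_0^{4\eta}$. So $s_0\ge c$, and $N\le C$ by (14). Hence $G\le Cs^2$ on $B_{3/4}$, and (6) bounds $D^2u$ there.

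Now $A[u]$ lies a.e. in a compact set $\mathcal K\subset\Gamma$. The operator $\tilde F(X)=\min_{Y\in\mathcal K}DF(Y):X$ is concave and uniformly elliptic, and it equals $F$ on $\mathcal K$. The $C^{1,1}$ function $u$ solves
$$\tilde F\big(D^2u-H[u](x)\big)=f[u](x)$$
almost everywhere, hence in the viscosity sense. Here $H[u]$ is Lipschitz and $f[u]$ is Hölder continuous. The Evans–Krylov and Caffarelli estimates [CC, Theorems 6.6 and 8.1] give $u\in C^{2,\alpha'}_{\rm loc}(B_{3/4})$. $\square$

Taking $a=1-\beta$, where we may assume $\beta<1$, proves case 2 of Theorem 1.

### 5.3. Proof of Theorem 2

Suppose first that $H$ is uniformly convex and $u$ is a supersolution. Take $\omega_0=s^{2-a}$ with $a=1/(k+1)$. For large $N$, (16) allows us to apply Lemma 6(c), so $N\le M\le C$. Proposition 7 then shows that $u$ is classical. Together with Lemma 5(b), this proves (a).

For (b), condition (2) and compactness give $b>0$ such that $H+b\,\xi\otimes\xi$ is uniformly convex on $\overline B_3\times[\min u,\max u]\times\overline B_L$. The function $\tilde u=e^{bu}/b$ is a viscosity solution of (1) with
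$$\tilde H=b\tilde z\,\big(H(x,z,\xi)+b\,\xi\otimes\xi\big),\qquad \tilde f=b\tilde z\,f(x,z,\xi),$$
where $z=b^{-1}\log(b\tilde z)$ and $\xi=\tilde\xi/(b\tilde z)$. For $\tilde u$ we may use the convex set
$$\tilde\Sigma=\{x\in\overline B_3,\ \min\tilde u\le\tilde z\le\max\tilde u,\ |\tilde\xi|\le bL\tilde z\}.$$
On this set $\tilde H$ is uniformly convex, so the previous paragraph applies. $\square$

### 5.4. A barrier from integrability

From now on $u\in W^{2,p_*}_{\rm loc}$ and $\omega_0=s^{2-a}$. Let $\ell$ be either $s_0M^{1/2}$ or $M^{-1/2}$. By (14), both $s_0/\ell$ and $\ell/\zeta_0$ are $O(N^{-1/2})$. Put
$$\mathcal E=\frac{1}{M^{p_*}s_0^{k-1}\ell^{\,n-k+1}}\int_{B_{2\ell}(x_0)}(\Delta v)^{p_*}.$$

**Lemma 8.** *For large $N$ there are $x\in B_\ell(x_0)$, $s\in[cs_0,Cs_0]$ and a smooth $\phi$ such that $u_s+\phi$ touches $u$ from below at $x$, and*
$$\sup_{B_{2s}(x)}G(\cdot,2s)\le Ch,\qquad (G'/s-G'')(x,s)\ge cM,\qquad |\phi(x)|+\ell|D\phi(x)|\le Ch,$$
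$$D^2\phi(x)-\frac h{\ell^2}\big(c\,\mathcal E^{-1/(n-k+1)}-C\big)I\in\Gamma. \tag{17}$$

*Proof.* Put $\tau=s/s_0$, $q=2-a/2$ and $\tau_1=16^{2/a}$. For now let $b$ be any smooth 1-Lipschitz function with $b(x_0)=0$. Maximise
$$G(x,s)-\frac h4\tau^q+\phi_1(x),\qquad \phi_1(x)=\frac h{4\ell}b(x)-4\tau_1^2h\frac{|x-x_0|^2}{\ell^2},$$
over $\overline B_\ell(x_0)\times[0,1]$, with $G(x,0)=0$. The value at $(x_0,s_0)$ is $3h/4$. Hence, by (15), a maximum point $(x,s)$ satisfies
$$4\max\{\tau^{1/2},\tau^{2-a}\}\ge\frac{G(x,s)}h\ge\frac12+\frac{\tau^q}4+4\tau_1^2\frac{|x-x_0|^2}{\ell^2}.$$
It follows that $1/64\le\tau\le\tau_1$ and $|x-x_0|<\ell$. So the maximum is interior. The conditions in $s$ give
$$G'/s=\tfrac q4M\tau^{q-2},\qquad G'/s-G''\ge\tfrac{q(2-q)}4M\tau^{q-2}.$$
Let $\phi$ be $\phi_1$ plus the constant that makes $\phi(x)=u(x)-u_s(x)$. All the assertions except (17) now follow, using (15).

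By (5) and the value of $G'/s$, there is $c_1=c_1(n,a)>0$ such that, *whatever $b$ is*, the point $x$ lies in
$$Z=\{y\in\overline B_\ell(x_0):\ \mu(B_{\tau_1s_0}(y))\ge c_1Ms_0^n\}.$$
In particular $Z$ is nonempty. Let $E$ be its open $s_0$-neighbourhood. For $y\in E$, Hölder's inequality gives $\int_{B_{2\tau_1s_0}(y)}(\Delta v)^{p_*}\ge cM^{p_*}s_0^n$. Integrating over $y\in E$, we find
$$|E|\le CM^{-p_*}\int_{B_{2\ell}(x_0)}(\Delta v)^{p_*}=C\,\mathcal E\,s_0^{k-1}\ell^{\,n-k+1}.$$

We now choose $b$. By Brenier's theorem [B], there is a convex 1-Lipschitz function $\psi$ on $\mathbb R^n$ whose gradient transports normalised Lebesgue measure on $E$ to that on $B_1$. Its Alexandrov Hessian satisfies $\det D^2\psi=|B_1|/|E|$ a.e. in $E$ [M]. Take $b=\psi_{s_0}-\psi_{s_0}(x_0)$.

Then $0\le D^2b\le(C/s_0)I$. By concavity of $\det^{1/n}$, we also have $\det D^2b\ge|B_1|/|E|$ on $Z$. So on $Z$ the $k$-th largest eigenvalue $\lambda$ of $D^2b$ satisfies
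$$(C/s_0)^{k-1}\lambda^{n-k+1}\ge|B_1|/|E|,\qquad\text{hence}\qquad \ell\lambda\ge c\,\mathcal E^{-1/(n-k+1)}.$$
Finally, $D^2b\ge\lambda\pi$ for an orthogonal projection $\pi$ of rank $k$. Since $\pi\in\Gamma$, we have $\pi-c(n,k)I\in\Gamma$. Thus $D^2b-c\lambda I\in\Gamma$ on $Z$, which gives (17). $\square$

### 5.5. Proof of case 1 of Theorem 1

**Step 1: strong solutions are supersolutions.** Note that $p_*\ge k$, so Lemma 5 applies. Put
$$r=p_*+\frac{n-k+1}2=n+\frac{(k-1)^2}2,\qquad a=\frac nr<1,\qquad \ell=s_0M^{1/2}.$$
Then $h/\ell^2=1$. Since $M\ge Ns_0^{-a}$,
$$\mathcal E\le M^{-r}s_0^{-n}\int_{B_1}(\Delta v)^{p_*}\le N^{-r}\int_{B_1}(\Delta v)^{p_*}.$$
Recall that $D^2u_s+2C_0I\in\Gamma$. For large $N$, (17) therefore gives $D^2(u_s+\phi)(x)-C_1I\in\Gamma$, contradicting Lemma 5(a).

So $G\le Cs^{2-a}$ locally. By (7), $u$ is within $Cs^{2-a}$ of an affine function on each small ball of radius $s$. Hence $u\in C^{1,1-a}_{\rm loc}$, and $u$ is a supersolution by Lemma 5(b).

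**Step 2: the critical exponent.** Now $u$ is a supersolution, whether it was given as a strong or a viscosity solution. Repeat the construction of §5.1 with $a=1/(k+1)$. Lemma 6(a), applied to $(x_0,s_0,\phi_0)$, gives
$$M^{k+1}s_0^2\ge c.$$
Take $\ell=M^{-1/2}$, so that $h/\ell^2=M^2s_0^2$. Because $p_*-\frac{n-k+1}2=\frac{k^2-1}2$,
$$\mathcal E=(M^{k+1}s_0^2)^{-(k-1)/2}\int_{B_{2\ell}(x_0)}(\Delta v)^{p_*}\le C\int_{B_{2\ell}(x_0)}(\Delta v)^{p_*}.$$
Since $\ell\le N^{-1/2}$, the right side is as small as we wish when $N$ is large.

The triple $(x,s,\phi)$ from Lemma 8 satisfies (8) with fixed $K$ and $\delta$. By (17), it also satisfies the hypothesis of Lemma 6(b) when $\mathcal E$ is small. Hence $N\le M\le C$.

Thus $N$ is bounded independently of $\epsilon$, and $G\le Cs^{2-1/(k+1)}$ locally. Proposition 7 completes the proof. Step 1 was used only qualitatively, so the estimate has the dependence stated in Section 1. $\square$

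## 6. Proof of Theorem 3

Near the singular set of each example, the augmented Hessian has $k-1$ comparable eigenvalues tending to $+\infty$, and its other eigenvalues are bounded. So $\sigma_1,\dots,\sigma_{k-1}>0$, and the matrix lies in $\Gamma$ as soon as $\sigma_k>0$.

### Example (a)

Let $w=w(r)$ with $r=|(x_1,\dots,x_k)|$, and put $h=(w')^2/2w$. The eigenvalues of $A_w$ are $w''-h$, $w'/r-h$ and $-h$, with multiplicities $1$, $k-1$ and $n-k$. Hence $r^{k-1}(\sigma_k(A_w)-w^{-k})$ is a smooth function of $(r,w,w',w'')$. At $r=0$ it equals
$$(w')^{k-1}\big(w''-(n-k+1)h\big).$$
The equation is therefore a regular ODE with initial data $w(0)=w'(0)=1$. The resulting function of $x$ is Lipschitz and not $C^1$. Since $|D^2w|\asymp1/r$, it lies in $W^{2,p}$ for $p<k$.

### Conventions for (b)–(e)

Put $m=k-1$ and $d=n-m$, and write $x=(y,t)\in\mathbb R^m\times\mathbb R^d$. For (Y$^-$) we use $u=1-w$, so that
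$$-A_w=D^2u+hI,\qquad h=\frac{|Du|^2}{2(1-u)}.$$
The constant curvature equation is $\sigma_k(D^2u+hI)=(1-u)^{-k}$.

Each $u$ below is $C^1$, and it is a $C^2$ solution away from $\{y=0\}$ in (b), or away from the origin in (c)–(e). So membership in $W^{2,p}$ follows from integrability of the pointwise Hessian.

At each singular point $(0,t_0)$ we will have
$$u=0,\quad Du=0,\quad h=0,\quad u(0,t)=o(|t-t_0|^2),\quad u(y,t_0)/|y|^2\to+\infty\ \text{ as }y\to0.$$
No $C^2$ function touches $u$ from above there. If $\varphi$ touches from below, then $D_t^2\varphi\le0$. So $D^2\varphi$ has at most $k-1$ positive eigenvalues and is not in $\Gamma$. Thus each example is a viscosity solution.

### Example (b)

Seek $u=u(r)$, $r=|y|$, in the parametric form
$$u'=\tau^m,\qquad r=\tau^{m+2}X(\tau),\qquad u=\tau^{2m+2}Y(\tau).$$
Let a dot denote $\tau\,d/d\tau$, and put $Z=(m+2)X+\dot X$. Then $u''=m/(\tau^2Z)$ and $u'/r=1/(\tau^2X)$. Hence
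$$\sigma_k(D^2u+hI)=\sum_{j=0}^m\binom{n-j}{k-j}\sigma_j(D^2u)\,h^{k-j}$$
is a smooth function of $(\tau,X,Y,Z)$ for $X,Z>0$ and small $\tau$. At $\tau=0$ it equals $md/(2X^{m-1}Z)$. So the equation can be solved locally as $Z=\mathcal Z(\tau,X,Y)$, with $\mathcal Z(0,X,Y)=\frac{md}2X^{1-m}$.

Together with $du=u'\,dr$, this gives the system
$$\dot\tau=\tau,\qquad \dot X=\mathcal Z-(m+2)X,\qquad \dot Y=\mathcal Z-(2m+2)Y.$$
It has an equilibrium with $\tau=0$ and $X,Y>0$, at which the eigenvalues are $1$, $-m(m+2)$ and $-(2m+2)$. The unstable curve is a graph over $\tau$, and it gives a solution with
$$u'\asymp r^{\beta_*},\qquad |D^2u|\asymp r^{\beta_*-1}=r^{-2/(k+1)}.$$
Thus $u\in C^{1,\beta_*}$, and $u\in W^{2,p}$ when $2p/(k+1)<k-1$.

### A partial Legendre transform

From now on $\xi\in\mathbb R^m$. Let $U(\xi,t)$ be $C^2$ and even in $\xi$, with vanishing 2-jet at the origin. Put
$$P=D_\xi^2U,\qquad Q=D_tD_\xi U,\qquad R=D_t^2U,$$
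and assume $P>0$ off the origin. Then $(\xi,t)\mapsto(y,t)=(D_\xi U,t)$ is a homeomorphism near $0$, with Jacobian $\det P$.

Define $u(y,t)=\xi\cdot y-U$. Then $Du=(\xi,-D_tU)$ and $u(0,t)=-U(0,t)$. Off the origin,
$$D^2u+hI=B^{\mathsf T}P^{-1}B+S,\qquad B=(I_m,-Q),\qquad S=hI-\operatorname{diag}(0,R).$$
We claim that
$$\det P\;\sigma_k(D^2u+hI)=d\,h-\Delta_tU+\Pi(P,Q,R,h), \tag{18}$$
where $\Pi$ is a polynomial, each monomial of which contains an entry of $(P,Q)$ and an entry of $(R,h)$.

Indeed, the left side of (18) is the coefficient of $\lambda^{n-k}$ in
$$\det\begin{pmatrix}P&-B\\ B^{\mathsf T}&\lambda I+S\end{pmatrix},$$
so it is a polynomial. It vanishes when $(R,h)=0$, since $B^{\mathsf T}P^{-1}B$ has rank $k-1$. For $Q=0$ and $P=\epsilon I\to0$, it tends to $d\,h-\operatorname{tr}R$. This proves the claim.

### Example (c)

By (18), the constant curvature equation becomes
$$d\,h-\Delta_tU+\Pi=(1-u)^{-k}\det P,\qquad h=\frac{|\xi|^2+|D_tU|^2}{2(1-u)},\quad u=\xi\cdot D_\xi U-U.$$
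Near the zero jet this can be solved analytically for $U_{t_1t_1}$. Let $\varrho=|(\xi,t)|$ and
$$U_4=\begin{cases}\frac14|\xi|^2|t|^2+|\xi|^4,& m\ge2,\\[2pt] \frac18\xi^2|t|^2+\frac d{48}\xi^4-\frac1{16(d+2)}|t|^4,& m=1.\end{cases}$$
This polynomial satisfies the equation up to $O(\varrho^4)$, and $D_\xi^2U_4\asymp\varrho^2I$.

The Cauchy–Kovalevskaya theorem gives an analytic solution $U$ with the Cauchy data of $U_4$ on $\{t_1=0\}$. Comparing Taylor coefficients shows that $U=U_4+O(\varrho^5)$. By uniqueness, $U$ is even in $\xi$.

Thus $P\asymp\varrho^2I$, $u(y,0)=c|y|^{4/3}$ and $u(0,t)=O(|t|^4)$. Moreover,
$$\int|D^2u|^p\,dx\asymp\int\varrho^{2m-2p}\,d\xi\,dt,$$
which is finite for $p<\frac n2+m$.

### Example (d)

Let $m\ge2$ and $\gamma>2m$. Put $c_0=\frac{md}{2(m+2)}$ and
$$\lambda=|t|^\gamma+c_0|\xi|^2,\qquad U=\frac m{2c_0(m+1)}\lambda^{1+1/m}-\frac{|t|^{\gamma+2}}{(\gamma+2)(\gamma+d)}.$$
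Then
$$y=\lambda^{1/m}\xi,\qquad P\asymp\lambda^{1/m}I,\qquad \det P=|t|^\gamma+\tfrac d2|\xi|^2\asymp\lambda.$$
Also $u(y,0)=c|y|^{1+\beta_*}$ and $u(0,t)=o(|t|^2)$.

Put $\theta=\frac1m-\frac2\gamma>0$. By homogeneity, each $t$-derivative of $\lambda^{1+1/m}$ costs a factor $\lambda^{-1/\gamma}$ and each $\xi$-derivative costs $\lambda^{-1/2}$, up to third order. Therefore
$$\Delta_tU=-|t|^\gamma+O(\lambda^{1+\theta}),\qquad R=O(\lambda),\qquad Q=O(\lambda^{1/2}),\qquad h=\tfrac12|\xi|^2+O(\lambda^2).$$
By (18), $g:=\sigma_k(D^2u+hI)=1+O(\lambda^\theta)$.

Off the origin $g$ is $C^1$, with $|D_xg|\le C\lambda^{-C}$. Also $|x|\asymp\lambda^{1/m}|\xi|+|t|$ lies between two positive powers of $\lambda$. Hence $|g-1|\le C|x|^c$ and $|Dg|\le C|x|^{-C}$. These two bounds imply that $g$ is Hölder continuous, with an exponent depending on $\gamma$. Take $f=g^{1/k}$.

Finally, $\int|D^2u|^p\,dx\asymp\int\lambda^{1-p/m}\,d\xi\,dt$, which is finite if
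$$p<m+\frac{m^2}2+\frac{md}\gamma. \tag{19}$$
As $\gamma\downarrow2m$, the right side tends to $p_*$.

### Example (e)

Let $m\ge2$, $\varrho=(|\xi|^2+|t|^{2m})^{1/(2m)}$ and $U=\varrho^{2m+2}$. Then $P\asymp\varrho^2I$, $u(y,0)=c|y|^{1+\beta_*}$ and $u(0,t)=-|t|^{2m+2}$. The computation leading to (19), now with $\gamma=2m$, gives $u\in W^{2,p}$ for all $p<p_*$.

Say that $g$ has *order* $j$ if $|D_\xi^iD_t^lg|\le C_{i,l}\,\varrho^{j-mi-l}$ in a punctured neighbourhood of $0$, for all $i,l$. The quantities $P,Q,R,\det P$ have orders $2,\ m+1,\ 2m,\ 2m$.

By the implicit function theorem, the equation
$$d\,h-\operatorname{tr}R+\Pi(P,Q,R,h)=e$$
has a smooth solution $h=\mathcal H(P,Q,R,e)$ near $0$, and $\mathcal H$ vanishes when $(R,e)=0$. Hence $h(\xi,t):=\mathcal H(P,Q,R,\det P)$ has order $2m$. Its second derivatives are bounded, so $h\in C^{1,1}$ near $0$.

Extend $h$ to $\mathbb R^n$ by a cutoff. Set $H=-h(\xi,t)I$, where $\xi$ stands for the first $m$ components of the gradient variable. By (18), $\sigma_k(A[u])=1$ off the origin. This completes the proof of Theorem 3. $\square$
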